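# An elementary proof of Sogge's Kakeya–Nikodym inequality, in sharp form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sogge bounded the $L^4$ norm of a Laplace eigenfunction on a closed surface in terms of its $L^2$ mass in geodesic tubes of width $\lambda^{-1/2}$. We give a short proof based on integration by parts and Plancherel's theorem. It uses no parametrix, oscillatory integral estimate or pseudodifferential calculus. It also yields the sharp form of the inequality, removing the logarithmic loss in the estimate of Blair and Sogge.

## 1. Introduction

Let $(M,g)$ be a smooth compact Riemannian surface without boundary, and let $-\Delta_g u=\lambda^2u$ with $\lambda\ge1$. Let $\Pi$ be the set of geodesic segments of length one, and $T_r(\gamma)$ the $r$-neighbourhood of $\gamma\in\Pi$. Put
$$K(u)=\sup_{\gamma\in\Pi}\int_{T_{\lambda^{-1/2}}(\gamma)}|u|^2\,dx .$$
Constants implicit in $\lesssim$ depend only on $(M,g)$.

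### Known results

Sogge [14] proved the universal bound $\|u\|_4^4\lesssim\lambda^{1/2}\|u\|_2^4$. Bourgain [4] bounded $\|u\|_4$ in terms of restrictions of $u$ to geodesics, with a loss of $\lambda^\varepsilon$. Sogge [15] then proved that, for every $\varepsilon>0$,
$$\|u\|_4^4\le \varepsilon\lambda^{1/2}\|u\|_2^4+C_\varepsilon\lambda^{1/2}\|u\|_2^2K(u)+C\|u\|_2^4, \tag{1}$$
with $C_\varepsilon=O(\varepsilon^{-2})$ as $\varepsilon\to0$.

Blair and Sogge obtained
$$\|u\|_4^4\le L(\lambda)\,\lambda^{1/2}\|u\|_2^2K(u),$$
first with $L(\lambda)=C_\varepsilon\lambda^\varepsilon$ [1], and then with $L(\lambda)=C(\log\lambda)^2$ for $\lambda\ge2$ [3]. The latter paper also contains lossless $L^p$ estimates for $4<p<6$. The problem of removing the loss at $p=4$ is raised in [1] and [12], and I know of no earlier solution. For higher dimensions see [2, 3, 9].

The shortest earlier proof of (1) that I know is the original one. It uses:

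- the oscillatory integral representation of a smoothed spectral projector, which comes from the wave parametrix and stationary phase;
- the Carleson–Sjölin condition and an off-diagonal form of Hörmander's bilinear estimate;
- an almost orthogonality estimate based on Gauss' lemma;
- the universal bound of [14].

The proofs in [1, 3] add a multiscale microlocal decomposition.

### What is new

**Theorem.** *There is a constant $C=C(M,g)$ such that every eigenfunction with $\lambda\ge1$ satisfies*
$$\|u\|_4^4\le C\lambda^{1/2}\,\|u\|_2^2\,K(u). \tag{2}$$

Thus (1) holds with its first and third terms deleted and with $C_\varepsilon$ independent of $\varepsilon$. Since $K(u)\le\|u\|_2^2$, the universal $L^4$ bound follows as well. The two sides of (2) are comparable both for plane waves on a flat torus and for highest weight spherical harmonics, so (2) is sharp.

The proof uses none of the four ingredients above, and it does not decompose $u$ into angular or dyadic pieces. Its only inputs are interior elliptic regularity, normal coordinates and the Jacobi equation, the invariance of Liouville measure, and Plancherel's theorem. Like the main theorem of [15], it concerns exact eigenfunctions on surfaces. We do not treat the quasimode and microlocal variants in [1, 3].

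### Sources of the ideas

Viewing an eigenfunction from a random base point, as in §3, is familiar from [5, 11]. Identity (8) is a differential form of the fact that four vectors of equal length in the plane with sum zero form two antipodal pairs. This fact underlies the $L^4$ arguments of Fefferman [8] and Zygmund [17]. Differentiating correlations of translated solutions is in the spirit of bilinear virial identities [13, 10]. That a windowed Fourier transform at scale $\lambda^{-1/2}$ is transported by the geodesic flow, as in §5, goes back to Córdoba–Fefferman [6] and Tataru [16]. No result of these papers is used.

## 2. Reduction to two propositions

By taking real and imaginary parts, we may assume that $u$ is real and nonzero.

We may also assume that $\lambda$ is large. Indeed, for $\lambda\le\lambda_0$ the function $u$ lies in a fixed finite-dimensional space, so $\|u\|_4\lesssim\|u\|_2$. Moreover boundedly many tubes then cover $M$, so $\|u\|_2^2\lesssim K(u)$.

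Set
$$h=\lambda^{-1},\qquad r=\lambda^{-1/2},\qquad \mu(x)=r^{-2}\int_{B(x,r)}u^2 ,$$
and assume that $6r$ is less than the injectivity radius.

**Proposition A.** $\displaystyle\int_M u^4\lesssim\int_M\mu^2$.

**Proposition B.** *For every continuous $w\ge0$ on $M$,*
$$\int_M w\mu\lesssim\|u\|_2^2\,\sup_{\gamma\in\Pi}\int_\gamma w\,ds .$$

*Proof of the Theorem.* Each $\gamma\in\Pi$ is a union of boundedly many minimizing segments, so it spends time $O(r)$ in any ball of radius $r$. By Fubini's theorem,
$$\int_\gamma\mu\,ds=r^{-2}\int_{T_r(\gamma)}u(x)^2\,\bigl|\{t\in[0,1]:\gamma(t)\in B(x,r)\}\bigr|\,dx\lesssim r^{-1}K(u).$$
Now apply Proposition A, and then Proposition B with $w=\mu$. ∎

## 3. The eigenfunction seen from a frame

Let $Z$ be the bundle of orthonormal frames $z=(x,e_1,e_2)$ of $M$. Give it the measure $dz$ defined by area in $x$ and the uniform probability measure on each fibre. For $v\in\mathbb R^2$ write $zv=v_1e_1+v_2e_2$.

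Let $\Phi^v_t$ be the flow on $Z$ that moves $x$ along the geodesic $\exp_x(t\,zv)$ and parallel transports the frame. Its generator is linear in $v$, and we write it as $X_v=v_1X_1+v_2X_2$. For $|v|=1$, the double cover $z\mapsto zv$ of the unit tangent bundle carries $\Phi^v_t$ to the geodesic flow. By Liouville's theorem, all the flows $\Phi^v_t$ therefore preserve $dz$. In particular,
$$\int_Z X_kq\,dz=0,\qquad \int_Z\varphi(\exp_x(zv))\,dz=\int_M\varphi \tag{3}$$
for smooth $q$ on $Z$ and continuous $\varphi$ on $M$.

Write $u$ in normal coordinates, with $h$ as the unit of length:
$$f(z,y)=u\bigl(\exp_x(h\,zy)\bigr),\qquad y\in D=\{y\in\mathbb R^2:|y|\le3h^{-1/2}\}.$$
On functions of $(z,y)$, the symbols $\partial_k,\nabla,\Delta$ denote Euclidean derivatives in $y$. They commute with $X_1$ and $X_2$. We write $q=\mathcal O(\delta)$ if, for $p=2,4$ and every multi-index $\alpha$,
$$\sup_{y\in D}\|\partial^\alpha q(\cdot,y)\|_{L^p(Z)}\le C_\alpha\,\delta\,\|u\|_p ,$$
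where $C_\alpha$ depends only on $\alpha$ and $(M,g)$.

The next lemma says that, up to errors of size $h$, the function $f$ solves the flat equation, and moving the frame has the same effect as translating $y$.

**Lemma.** *We have*
$$f=\mathcal O(1),\qquad (\Delta+1)f=\mathcal O(h),\qquad hX_kf-\partial_kf=\mathcal O(h)\quad(k=1,2).$$

*Proof.* After $B(x,h)$ is rescaled to unit size, the eigenvalue equation is uniformly elliptic with uniformly smooth coefficients. Interior regularity [7, §6.3.1] and Sobolev embedding give
$$h^j|\nabla_g^ju(x)|\le C_j\Bigl(h^{-2}\int_{B(x,h)}u^2\Bigr)^{1/2}.$$
By Hölder and Fubini, $h^j\|\nabla_g^ju\|_p\le C_j\|u\|_p$ for $p=2,4$. The chain rule gives
$$|\partial^\alpha f(z,y)|\le C_\alpha\sum_{j\le|\alpha|}h^j|\nabla_g^ju|\bigl(\exp_x(h\,zy)\bigr),$$
so (3) yields $f=\mathcal O(1)$.

If $m(z,v)$ is a fixed smooth function that is $O(|v|^2)$, then $m(z,hy)$ and all its $y$-derivatives are $O(h)$ on $D$. This is because $|hy|^2\le9h$ and each derivative produces a factor $h$. We apply this observation twice.

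First, in the normal coordinates $v\mapsto\exp_x(zv)$ we have $\Delta_g=\sum g^{kl}\partial_{v_k}\partial_{v_l}+\sum \beta^l\partial_{v_l}$. The coefficients are smooth in $(z,v)$, and $g^{kl}=\delta_{kl}+O(|v|^2)$. Hence
$$(\Delta+1)f=\sum_{k,l}(\delta_{kl}-g^{kl})(z,hy)\,\partial_k\partial_lf-h\sum_l \beta^l(z,hy)\,\partial_lf=\mathcal O(h).$$

Second, the derivatives of the point $\exp_x(zv)$ along $X_k$ and along $\partial_{v_k}$ are $J(1)$ and $\tilde J(1)$ respectively. Here $J,\tilde J$ are the Jacobi fields along $t\mapsto\exp_x(t\,zv)$ with
$$J(0)=e_k,\quad J'(0)=0,\qquad\tilde J(0)=0,\quad \tilde J'(0)=e_k .$$
This geodesic has speed $|v|$, so the Jacobi equation gives $J'',\tilde J''=O(|v|^2)$ on $[0,1]$. Thus $J(1)$ and $\tilde J(1)$ both equal the parallel translate of $e_k$ up to $O(|v|^2)$. Their difference is therefore $\sum_l m_{kl}(z,v)\partial_{v_l}$, with $m_{kl}$ smooth and $O(|v|^2)$. Hence
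$$hX_kf-\partial_kf=\sum_l m_{kl}(z,hy)\,\partial_lf=\mathcal O(h).\qquad∎$$

## 4. Proof of Proposition A

We suppress the variable $z$ in $f$. For $a,b,c\in\mathbb R^2$ of length at most $h^{-1/2}$, define
$$H(a,b,c)=\int_Z f(a)f(b)f(c)f(a+b+c)\,dz .$$
We write $Q\approx0$ if $Q$ and each of its derivatives are $O(h\|u\|_4^4)$.

**Step 1: a differential equation for $H$.** Let
$$N(a,b,c,y)=\int_Zf(a)f(b)f(c)f(y)\,dz,\qquad S=\nabla_a+\nabla_b+\nabla_c+\nabla_y .$$
The Lemma and Hölder's inequality give $(\Delta_a+1)N\approx0$, and likewise in $b$, $c$ and $y$. They also give $SN\approx0$. To see this, expand $\int_ZhX_k[f(a)f(b)f(c)f(y)]\,dz=0$ by the product rule, and replace each $hX_kf$ by $\partial_kf$. Since
$$2(\nabla_a+\nabla_y)\cdot(\nabla_b+\nabla_y)=(S-2\nabla_c)\cdot S+\Delta_c+\Delta_y-\Delta_a-\Delta_b, \tag{4}$$
it follows that
$$(\nabla_a+\nabla_y)\cdot(\nabla_b+\nabla_y)N\approx0. \tag{5}$$
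Now
$$H(a,b,c)=N(a,b,c,a+b+c), \tag{6}$$
and $H$ is symmetric in $a,b,c$. So (5) and the chain rule give
$$\nabla_a\cdot\nabla_bH\approx0,\qquad\nabla_a\cdot\nabla_cH\approx0,\qquad\nabla_b\cdot\nabla_cH\approx0. \tag{7}$$

Among three mutually orthogonal vectors in the plane, one must vanish. We use the following algebraic form of this fact, which is checked by expanding the right side:
$$\partial_{a_1}\partial_{b_1}\Delta_c=\partial_{c_2}^2\,(\nabla_a\cdot\nabla_b)+\partial_{b_1}\partial_{c_1}(\nabla_a\cdot\nabla_c)-\partial_{a_2}\partial_{c_2}(\nabla_b\cdot\nabla_c). \tag{8}$$
Put $e=(1,0)$ and $G(s,t)=(\Delta_cH)(se,te,0)$. By (7) and (8),
$$|\partial_s\partial_tG(s,t)|\lesssim h\|u\|_4^4\qquad\text{for }|s|,|t|\le h^{-1/2}. \tag{9}$$

**Step 2: the values of $G$.** Explicitly,
$$G(s,t)=\int_Z f(se)f(te)\;\Delta_c\bigl[f(c)f(c+(s+t)e)\bigr]\Big|_{c=0}\,dz .$$
At the origin of normal coordinates, $\Delta$ agrees with $h^2\Delta_g$. Also, multiplying the eigenvalue equation by $u^3$ and integrating gives $\lambda^2\int u^4=3\int u^2|\nabla_g u|^2$. Therefore
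$$G(0,0)=h^2\int_Mu^2\Delta_g(u^2)=-4h^2\int_Mu^2|\nabla_g u|^2=-\tfrac43\|u\|_4^4. \tag{10}$$

Let $\Gamma(s)=\int_Zf(0)^2f(se)^2\,dz$. Invariance of $dz$ under the flow $\Phi^e$ gives $\int_Zf(se)^2f(te)^2\,dz=\Gamma(s-t)$. By Hölder's inequality and $f=\mathcal O(1)$,
$$|G(s,t)|\lesssim\Gamma(s-t)^{1/2}\,\|u\|_4^2. \tag{11}$$

**Step 3: integration over a square.** For $0\le s\le h^{-1/2}$, integrate (9) over $[0,s]\times[-s,0]$. This gives
$$|G(0,0)|\le|G(s,0)|+|G(0,-s)|+|G(s,-s)|+Chs^2\|u\|_4^4 .$$
Fix $0<\delta\le1/4$ with $C\delta^2\le1$. For $s\le\delta h^{-1/2}$, (10) lets us absorb the last term into the left side. Then (11) yields
$$\|u\|_4^4\lesssim\Gamma(s)+\Gamma(2s)\qquad\text{for }0\le s\le\delta h^{-1/2}.$$
Multiply by $hs$ and integrate over this range. Using geodesic polar coordinates about $x$, with radius $hs$, we obtain
$$\|u\|_4^4\lesssim h\int_0^{h^{-1/2}/2}\Gamma(s)\,s\,ds\lesssim r^{-2}\iint_{\operatorname{dist}(x,x')<r/2}u(x)^2u(x')^2\,dx\,dx' .$$
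On the other hand,
$$\int_M\mu^2=r^{-4}\iint u(x)^2u(x')^2\,|B(x,r)\cap B(x',r)|\,dx\,dx' .$$
When $\operatorname{dist}(x,x')<r/2$, the intersection contains $B(x,r/2)$ and so has area $\gtrsim r^2$. This proves Proposition A. ∎

## 5. Proof of Proposition B

Let $W=\sup_{\gamma\in\Pi}\int_\gamma w\,ds$, and regard $w$ as a function on $Z$.

**Step 1: a transport inequality.** Let $\omega\in\mathbb R^2$ be a unit vector and let $\rho\ge0$ be smooth on $Z$. For $0\le t\le1$,
$$\rho(\Phi^\omega_tz)\le\rho(z)+\int_0^1|X_\omega\rho|(\Phi^\omega_sz)\,ds .$$
Multiply by $w(\Phi^\omega_tz)$ and integrate over $t\in[0,1]$ and $z\in Z$. Since $\int_0^1w(\Phi^\omega_tz)\,dt\le W$ and $dz$ is invariant,
$$\int_Zw\rho\,dz\le W\int_Z\bigl(\rho+|X_\omega\rho|\bigr)\,dz. \tag{12}$$

**Step 2: an almost invariant density.** Fix a real $\psi_0\in C_c^\infty(\{|y|<2\})$ equal to $1$ on the unit disc. Put $\psi(y)=\psi_0(h^{1/2}y)$ and $F=\psi f$, and define
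$$R=2h\sum_k\partial_kX_kF+(1-\Delta)F. \tag{13}$$
When we expand this, the terms $2\nabla\psi\cdot\nabla f$ cancel, leaving
$$R=\psi\,(\Delta+1)f-f\Delta\psi+2\sum_k\partial_k\bigl[\psi\,(hX_kf-\partial_kf)\bigr].$$
By the Lemma and $\Delta\psi=h(\Delta\psi_0)(h^{1/2}y)$, we have $F=\mathcal O(1)$ and $R=\mathcal O(h)$. Both are supported in a $y$-disc of area $O(h^{-1})$. So, with norms taken in $L^2(Z\times\mathbb R^2)$,
$$\|\nabla F\|\lesssim h^{-1/2}\|u\|_2,\qquad\|R\|\lesssim h^{1/2}\|u\|_2. \tag{14}$$

The unitary Fourier transform in $y$ turns (13) into
$$\hat R=2ih\,X_\xi\hat F+(1+|\xi|^2)\hat F .$$
Multiplying by $\overline{\hat F}$ and taking imaginary parts gives
$$h\,X_\xi|\hat F|^2=\operatorname{Im}\bigl(\hat R\,\overline{\hat F}\bigr).$$
For $\xi\ne0$, take $\omega=\xi/|\xi|$ and $\rho=|\xi|^2|\hat F(\cdot,\xi)|^2$. Then $|X_\omega\rho|\le h^{-1}|\xi||\hat F||\hat R|$. Apply (12) and integrate in $\xi$. By Plancherel, Cauchy–Schwarz and (14),
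$$\int_Zw\int_{\mathbb R^2}|\nabla F|^2\,dy\,dz\le W\bigl(\|\nabla F\|^2+h^{-1}\|\nabla F\|\,\|R\|\bigr)\lesssim h^{-1}W\|u\|_2^2. \tag{15}$$

**Step 3: return to $\mu$.** Fix a frame $z$ at $x$. Then $F(z,\cdot)$ is the function $\chi u$ written in rescaled normal coordinates, where $\chi$ is a smooth cutoff equal to $1$ on $B(x,r)$. In two dimensions the Dirichlet integral is scale invariant, and in normal coordinates $g$ is comparable to the Euclidean metric. Hence
$$\int_{\mathbb R^2}|\nabla F|^2dy\gtrsim\int_M|\nabla_g(\chi u)|^2=\int_M\Bigl(\langle\nabla_g u,\nabla_g(\chi^2u)\rangle+u^2|\nabla_g\chi|^2\Bigr)\ge\lambda^2\int_M\chi^2u^2\ge h^{-1}\mu(x).$$
Inserting this in (15) gives $\int_Mw\mu\lesssim W\|u\|_2^2$. This proves Proposition B and completes the proof of the Theorem. ∎

## References

1. M. D. Blair and C. D. Sogge, *Refined and microlocal Kakeya–Nikodym bounds for eigenfunctions in two dimensions*, Anal. PDE 8 (2015), 747–764.
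2. M. D. Blair and C. D. Sogge, *On Kakeya–Nikodym averages, $L^p$-norms and lower bounds for nodal sets of eigenfunctions in higher dimensions*, J. Eur. Math. Soc. 17 (2015), 2513–2543.
3. M. D. Blair and C. D. Sogge, *Refined and microlocal Kakeya–Nikodym bounds of eigenfunctions in higher dimensions*, Comm. Math. Phys. 356 (2017), 501–533.
4. J. Bourgain, *Geodesic restrictions and $L^p$-estimates for eigenfunctions of Riemannian surfaces*, in Linear and Complex Analysis, Amer. Math. Soc., 2009, 27–35.
5. J. Bourgain, *On toral eigenfunctions and the random wave model*, Israel J. Math. 201 (2014), 611–630.
6. A. Córdoba and C. Fefferman, *Wave packets and Fourier integral operators*, Comm. Partial Differential Equations 3 (1978), 979–1005.
7. L. C. Evans, *Partial Differential Equations*, 2nd ed., Amer. Math. Soc., 2010.
8. C. Fefferman, *A note on spherical summation multipliers*, Israel J. Math. 15 (1973), 44–52.
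9. C. Gao, S. Wu and Y. Xi, *Sharp microlocal Kakeya–Nikodym estimates for eigenfunctions with applications*, arXiv:2509.01116.
10. M. Ifrim and D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, Forum Math. Pi 11 (2023).
11. M. Ingremeau, *Local weak limits of Laplace eigenfunctions*, Tunis. J. Math. 3 (2021), 481–515.
12. C. Miao, C. D. Sogge, Y. Xi and J. Yang, *Bilinear Kakeya–Nikodym averages of eigenfunctions on compact Riemannian surfaces*, J. Funct. Anal. 271 (2016), 2752–2775.
13. F. Planchon and L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009), 261–290.
14. C. D. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988), 123–138.
15. C. D. Sogge, *Kakeya–Nikodym averages and $L^p$-norms of eigenfunctions*, Tohoku Math. J. 63 (2011), 519–538; arXiv:0907.4827.
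16. D. Tataru, *Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation*, Amer. J. Math. 122 (2000), 349–376.
17. A. Zygmund, *On Fourier coefficients and transforms of functions of two variables*, Studia Math. 50 (1974), 189–201.
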